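\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{a4}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ec}{\mathscr{E}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Gc}{\mathscr{G}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\dbar}{\overline\partial}

\title{Exceptional minimal sets on every projective manifold of dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be any complex projective manifold of dimension $n\geq 4$. We construct on $X$ a singular holomorphic foliation by curves, with ample normal determinant, which has an exceptional minimal set. This set is a compact real analytic Levi-flat three-manifold avoiding the singularities. For $n\geq 6$, one foliation has a continuum of such sets, hence uncountably many extremal harmonic currents. We also find a Levi-flat three-manifold with dense leaves in every projective threefold.
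\end{abstract}

\noindent
{\bf Classification AMS 2020:} Primary: 37F75, 32S65; Secondary: 32V40, 32U40.


\section{Introduction}\label{Intro}

Camacho, Lins Neto and Sad \cite{CLS} asked whether each leaf of a holomorphic foliation of $\P^2$ must accumulate on a singular point. A negative answer amounts to the existence of an exceptional minimal set. For foliations of codimension one in higher dimension the answer is positive. This was proved by Lins Neto \cite{LinsNeto} for $\P^n$, and then in the following general form, conjectured by Brunella \cite{Brunella}.

\begin{theorem}\label{thm_AB}{\rm (Adachi--Brinkschulte \cite{AB})}
Let $\Fc$ be a holomorphic foliation of codimension one, with ample normal bundle, on a compact complex manifold of dimension at least $3$. Then the closure of each leaf meets the singular set of $\Fc$.
\end{theorem}

Much less is known for foliations by curves. Loray and Rebelo \cite{LR} found open sets of foliations on $\P^n$ all of whose leaves are dense. Corr\^ea and Reis \cite{CR} recently obtained, on every projective surface, open sets of foliations with no compact invariant set in the regular locus. The classical examples of exceptional minimal sets are suspensions and their branched covers, see for instance \cite{DO,DD}. They live on manifolds which fiber over a curve. Riemann surface laminations can be embedded in projective spaces under mild hypotheses \cite{OS,Deroin,FSW}, but these embeddings do not come with an ambient holomorphic foliation. To our knowledge, the literature contains no exceptional minimal set on any $\P^n$.

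We solve the minimal set problem for foliations by curves on \underline{all} projective manifolds of dimension at least four. Nothing is assumed on the fundamental group, the Picard group or the Kodaira dimension. The terminology is recalled in Section \ref{Background}.

\begin{theorem}\label{thm_main}{\rm (Main Theorem).}
Let $X$ be a connected projective manifold of dimension $n\geq 4$ and let $H$ be a very ample line bundle on $X$. Then there is a singular holomorphic foliation by curves $\Fc$ on $X$, with $\det N_\Fc\simeq H^{n+21}$, which has an exceptional minimal set $\Lambda$. Moreover, $\Lambda$ is a real analytic Levi-flat three-manifold.
\end{theorem}

The theorem applies, for example, to simple abelian varieties, to hypersurfaces of any degree and to compact ball quotients. It shows that the analogue of Theorem \ref{thm_AB} for foliations by curves fails on each manifold concerned.

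The proof starts from a Riccati foliation on an affine line bundle $A$ over a curve, with an invariant circle bundle. The foliation acts as a derivation on the graded algebra of sections over $A$. This is modeled on the differential equations of Halphen and Ramanujan for quasimodular forms. Over a compact curve the ring of quasimodular forms is not finitely generated \cite{Azaiez}, and we want very few generators. The heart of the paper is the choice of an $A$ for which five sections embed the cone over $A$ and generate a subalgebra stable under the derivation. This yields a polynomial vector field on $\C^5$, and so a foliation on a weighted projective space of dimension four. A generic pull-back to $X$ creates new singularities, but only in real codimension four. They miss the circle bundle, which has dimension three.

With two more dimensions the minimal set can be moved in a family.

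\begin{theorem}\label{thm_family}
If $n\geq 6$, the foliation in Theorem \ref{thm_main} can be chosen to have pairwise disjoint exceptional minimal sets $\Lambda_\lambda$, indexed by the points $\lambda$ of a disc. Each of them is a real analytic Levi-flat three-manifold.
\end{theorem}

A foliation by curves of degree $d$ on $\P^n$ has normal determinant $\mathcal O(n+d)$. So the choice $H=\mathcal O(1)$ gives the following.

\begin{corollary}\label{cor_Pn}
For every $n\geq 4$, there is a foliation by curves of degree $21$ on $\P^n$ with an exceptional minimal set.
\end{corollary}

We give two applications. On every projective manifold of dimension at least six, some foliation has uncountably many extremal harmonic currents, supported away from its singularities (Theorem \ref{thm_currents}). In dimension three we do not obtain a foliation, but we still obtain the Levi-flat manifold (Theorem \ref{thm_threefold}).

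Section \ref{Background} fixes the definitions and states the two existence theorems that we use. The polynomial vector field is built in Section \ref{Construction}. Theorems \ref{thm_main} and \ref{thm_family} are proved in Section \ref{Proofs}. Section \ref{Applications} contains the applications and a list of the cases left open.


\section{Background}\label{Background}

Let $X$ be a connected complex manifold of dimension $n$. A {\it singular holomorphic foliation by curves} $\Fc$ on $X$ is given by a line bundle $\det N_\Fc$, called its {\it normal determinant}, and a section
$$\omega\in H^0(X,\Omega_X^{n-1}\otimes\det N_\Fc)$$
whose zero set $E$ has codimension at least two. We call $E$ the {\it singular set}. The kernel of $\omega$ is a holomorphic line field on $X\setminus E$, whose maximal integral curves are the {\it leaves}. A subset of $X\setminus E$ is {\it saturated} if it is a union of leaves.

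\begin{definition}\rm
An {\it exceptional minimal set} of $\Fc$ is a nonempty compact saturated set $\Lambda\subset X\setminus E$, different from $X$ and from a single leaf, such that each of its leaves is dense in $\Lambda$.
\end{definition}

By a {\it Levi-flat three-manifold} in $X$ we mean a compact connected set $M$ which is locally of the form $f^{-1}(\gamma)$. Here $f$ is a holomorphic submersion to $\C^{n-1}$ and $\gamma$ is an embedded real analytic arc. So $M$ is always real analytic. The fibers of $f$ over $\gamma$ are tangent to the complex lines $T_pM\cap iT_pM$, and they glue to the {\it leaves} of $M$. We call $M$ {\it minimal} if all its leaves are dense in $M$.

A holomorphic map $\varphi$ is {\it transverse} at $x$ to a leaf $\mathcal L$ through $\varphi(x)$ if the image of $d\varphi(x)$ and the tangent line of $\mathcal L$ span the tangent space of the target.

A {\it directed harmonic current} is a positive $\partial\dbar$-closed current of bidimension $(1,1)$ which is tangent to the leaves.

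\begin{theorem}\label{thm_Garnett}{\rm (Garnett \cite{Garnett}, see also \cite{BS})}
Every nonempty compact saturated subset of $X\setminus E$ supports a nonzero directed harmonic current.
\end{theorem}

Let $C$ be a compact connected Riemann surface and $L$ a line bundle on $C$. An {\it affine bundle over $L$} is a holomorphic fiber bundle $A\to C$ on whose fibers those of $L$ act simply transitively and holomorphically. Fix a smooth section $s_0$ of $A$. There is a $(0,1)$-form $\beta$ with values in $L$ such that the local holomorphic sections of $A$ are the $s_0+s$ with $\dbar s=\beta$. Changing $s_0$ changes $\beta$ by an arbitrary $\dbar$-exact form. The class $[\beta]\in H^1(C,L)$ is zero if and only if $A$ has a global holomorphic section.

A {\it holomorphic affine chart} of $A$ consists of a coordinate $z$ on $C$, a local holomorphic frame $\epsilon$ of $L$, and a local holomorphic section $s_1$ of $A$. The point $s_1(z)+\tau\epsilon(z)$ then has coordinates $(z,\tau)$. A {\it Riccati foliation} on $A$ is a nonsingular foliation given in each such chart by
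\begin{equation}\label{eq_Riccati}
{d\tau\over dz}=\Phi(z,\tau),
\end{equation}
where $\Phi$ is holomorphic and is a polynomial of degree at most two in $\tau$.

\begin{theorem}\label{thm_KW}{\rm (Kazdan--Warner \cite[Section 10]{KW})}
Let $\Delta$ be the Laplacian of a conformal metric on $C$. Let $f\geq 0$ be smooth and not identically zero. Then the equation $\Delta\psi=1-fe^{-\psi}$ has a smooth solution.
\end{theorem}

The solution is unique. Indeed, two solutions satisfy
$$(\psi_1-\psi_2)\Delta(\psi_1-\psi_2)=f(\psi_1-\psi_2)(e^{-\psi_2}-e^{-\psi_1})\geq 0.$$
Integrating, we see that $\psi_1-\psi_2$ is constant, and then that it is zero. The linearized operator $\Delta-fe^{-\psi}$ is invertible. So the implicit function theorem shows that $\psi$ depends continuously on $f$, in H\"older norms.


\section{Main construction}\label{Construction}

We first produce invariant circle bundles. Equation (\ref{eq_curvature}) below is the rank one reduction of the self-duality equations studied by Hitchin \cite{Hitchin}. We need to prescribe the Dolbeault class of a solution instead of its holomorphic differential. A problem of this type was solved variationally by Gon\c{c}alves and Uhlenbeck \cite{GU}. Here a degree argument is enough.

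\begin{proposition}\label{prop_circle}
Assume that $\deg L>0$, and let $A$ be an affine bundle over $L$ without holomorphic section. Then $A$ carries a Riccati foliation with a saturated circle bundle $M\subset A$, which is a minimal Levi-flat three-manifold.
\end{proposition}

\begin{proof}
{\bf Step 1:} {\it a metric for each differential.}

Let $\eta\in H^1(C,L)$ be the class of $A$. By Serre duality, $H^1(C,L)$ is the dual of $W:=H^0(C,K_C\otimes L^{-1})$. Since $\eta\neq0$, we have $W\neq 0$.

Take $\rho\in W\setminus\{0\}$ and write locally $\rho=r\,dz\otimes\epsilon^{-1}$. We represent a Hermitian metric on $L$ by $h=|\epsilon|^2$, and we ask that
\begin{equation}\label{eq_curvature}
-\partial_z\partial_{\bar z}\log h={2|r|^2\over h}.
\end{equation}
Fix a metric $h_0$ with $\kappa:=-\partial_z\partial_{\bar z}\log h_0>0$, and put $h=h_0e^\psi$. Then (\ref{eq_curvature}) is the equation of Theorem \ref{thm_KW}, with $\Delta=\kappa^{-1}\partial_z\partial_{\bar z}$ and $f=2|r|^2/(\kappa h_0)$. So it has a unique solution $h$, which is continuous in $\rho$. The expression
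$$\rho^*:={\bar r\over h}\,d\bar z\otimes\epsilon$$
does not depend on $z$ and $\epsilon$. It defines a class $[\rho^*]\in H^1(C,L)=W^*$.

\smallskip
\noindent{\bf Step 2:} {\it there is $\rho$ with $[\rho^*]=\eta$.}

We normalize the Serre pairing so that
$$\langle[\rho^*],\rho\rangle=\int_C{|r|^2\over h}\,i\,dz\wedge d\bar z>0.$$
Choose a Hermitian product on $W$ and let $J:W\to W^*$ be the associated antilinear isomorphism. Both $[\rho^*]$ and $J\rho$ are positive on $\rho$, so the segment joining them avoids $0$. Hence, as maps from the unit sphere of $W$ to $W^*\setminus\{0\}$, the maps $\rho\mapsto[\rho^*]$ and $J$ are homotopic. The first one thus has degree $\pm1$ and meets every real ray. We obtain $\rho$ with $[\rho^*]=a\eta$ and $a>0$. Replacing $(\rho,h)$ by $(a\rho,a^2h)$ preserves (\ref{eq_curvature}) and divides $\rho^*$ by $a$. This completes Step 2.

\smallskip
\noindent{\bf Step 3:} {\it the foliation.}

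By Step 2, we can choose the smooth section $s_0$ of $A$ so that $\beta=\rho^*$. Write the points of $A$ as $s_0+s$ with $s=t\epsilon$. Let $\nabla$ be the Chern connection of $h$, and consider the global equation $\nabla s=-\rho s^2+\rho^*$. Locally it reads
\begin{equation}\label{eq_system}
\partial_zt=-t\,\partial_z\log h-rt^2,\qquad \partial_{\bar z}t={\bar r\over h}.
\end{equation}
The two mixed second derivatives of $t$ given by (\ref{eq_system}) differ by
$$t\Big(\partial_z\partial_{\bar z}\log h+{2|r|^2\over h}\Big),$$
which vanishes by (\ref{eq_curvature}). So the system is completely integrable.

The second equation in (\ref{eq_system}) says that the solutions are holomorphic sections of $A$. In a holomorphic affine chart we have $\tau=t-t_1(z)$, where $\partial_{\bar z}t_1=\bar r/h$. The system becomes $\partial_{\bar z}\tau=0$, $\partial_z\tau=\Phi(z,\tau)$, with $\Phi$ of degree at most two in $\tau$. Integrability now means that $\partial_{\bar z}\Phi=0$. We have thus defined a Riccati foliation.

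Along a solution of (\ref{eq_system}),
$$\partial_z(h|t|^2)=rt\,(1-h|t|^2).$$
It follows that the circle bundle $M:=\{h|t|^2=1\}$ is saturated. In a flow box it is the product of a plaque with an arc of a round circle in a fiber. So it is a Levi-flat three-manifold.

\smallskip
\noindent{\bf Step 4:} {\it minimality.}

The holonomy of a Riccati equation acts on the compactified fibers by M\"obius maps. Here it preserves the circles of $M$ and the discs that they bound. So $M$ is the suspension of a representation of $\pi_1(C)$ onto a subgroup $\Gamma$ of ${\rm PSL}_2(\R)$. Its Euler number is $\deg L\neq0$.

This forces all orbits on the circle to be dense, as is well known (see \cite{Ghys} for a more general result). Indeed, otherwise $\Gamma$ is elementary or is a Fuchsian group of the second kind. In the first case $\Gamma$ is solvable and preserves a probability measure on the circle. In the second case it is virtually free, so $H^2(\Gamma,\R)=0$. In both cases the Euler number vanishes.
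\end{proof}

We now choose $C$, $L$ and $A$. Give the variables $g_1,g_2,c_1,c_2$ the weights $1,1,4,4$, and set
$$p_1:=g_1^{12}+g_2^{12},\qquad p_2:=g_1^{12}-g_2^{12},\qquad B:=\C[g_1,g_2,c_1,c_2]/(c_1^3-p_1,\ c_2^3-p_2).$$
The graded algebra $B=\bigoplus B_j$ is a free $\C[g_1,g_2]$-module with basis
\begin{equation}\label{eq_basis}
c_1^ac_2^b,\qquad 0\leq a,b\leq 2.
\end{equation}
Let $\widehat C\subset\C^4\setminus\{0\}$ be defined by $c_1^3=p_1$ and $c_2^3=p_2$. Since $g=(g_1,g_2)$ does not vanish on $\widehat C$, the weighted action of $\C^*$ is free there. Put $C:=\widehat C/\C^*$. Let $L$ be the line bundle on $C$ whose local sections are the functions of weight one on $\widehat C$.

\begin{lemma}\label{lem_curve}
The curve $C$ is smooth and connected. We have $\deg L=9$, $K_C\simeq L^{14}$, and $H^0(C,L^j)=B_j$ for all $j$.
\end{lemma}

\begin{proof}
The binary form $p_1p_2$ has simple roots. So at a point of $\widehat C$ at most one $c_i$ vanishes, and in that case $dp_i\neq0$. The Jacobian criterion shows that $\widehat C$ is smooth.

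Thus $B$ is a complete intersection of dimension two with an isolated singularity, and so it is normal. Holomorphic functions on $\widehat C$ extend across the origin. This gives $H^0(C,L^j)=B_j$, and the case $j=0$ shows that $C$ is connected. The map $[g_1:g_2]:C\to\P^1$ has degree $9$, whence $\deg L=9$. Finally, the residue of
$${dg_1\wedge dg_2\wedge dc_1\wedge dc_2\over(c_1^3-p_1)(c_2^3-p_2)}$$
is a nowhere vanishing $2$-form on $\widehat C$ of weight $10-24=-14$. Its contraction with the Euler field trivializes $K_C\otimes L^{-14}$.
\end{proof}

Consider $\C^5$ with coordinates $(g_1,g_2,v_0,v_1,v_2)$, of weights $(1,1,3,3,3)$. On this space, $c_1$ and $c_2$ will denote the polynomials
\begin{equation}\label{eq_c}
c_1=g_2v_0-g_1v_1,\qquad c_2=g_2v_1-g_1v_2.
\end{equation}
Over $\{g\neq0\}$, the map $(g,v)\mapsto(g,c)$ is a surjective submersion. Its fibers are the orbits of the translations
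\begin{equation}\label{eq_translation}
v\longmapsto v+s\,(g_1^2,\,g_1g_2,\,g_2^2),\qquad s\in\C.
\end{equation}
Let $\widehat A$ be the preimage of $\widehat C$. It is a closed complex submanifold of $\{g\neq0\}$. The parameter $s$ has weight one, so $A:=\widehat A/\C^*$ is an affine bundle over $L$.

A holomorphic section of $A$ would give $v_0,v_1\in B_3$ with $c_1=g_2v_0-g_1v_1$ in $B$. This is impossible by (\ref{eq_basis}), because $B_3\subset\C[g_1,g_2]$. So Proposition \ref{prop_circle} applies. We fix the Riccati foliation and the circle bundle $M\subset A$ that it provides.

Let $\Pc_j^i$ be the space of holomorphic functions of weight $j$ on $\widehat A$ which have degree at most $i$ on the fibers of $\widehat A\to\widehat C$. For $f\in\Pc^i_j$, let $\sigma_i(f)$ be the coefficient of $s^i$ in the translate of $f$ by (\ref{eq_translation}). This is a holomorphic function of weight $j-i$ on $\widehat C$. By Lemma \ref{lem_curve},
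\begin{equation}\label{eq_symbol}
\sigma_i:\Pc^i_j\to B_{j-i},\qquad \ker\sigma_i=\Pc_j^{i-1},\qquad \Pc^0_j=B_j.
\end{equation}

\begin{lemma}\label{lem_D}
There is a holomorphic vector field $D$ on $\widehat A$ which is nowhere tangent to the $\C^*$-orbits and projects onto the line field of the Riccati foliation. It maps $\Pc^i_j$ into $\Pc^{i+1}_{j+14}$.
\end{lemma}

\begin{proof}
In a holomorphic affine chart, regard the frame $\epsilon$ as a function of weight one. Then $(z,\tau,\epsilon)$ are coordinates on $\widehat A$. Under a fixed isomorphism $K_C\simeq L^{14}$ we have $dz=\theta(z)\epsilon^{14}$, where $\theta$ has no zero. With $\Phi$ as in (\ref{eq_Riccati}), put
$$D:=\theta\,\epsilon^{14}\big(\partial_z+\Phi\,\partial_\tau-(\partial_\tau\Phi)\,\epsilon\,\partial_\epsilon\big).$$
This does not depend on the choice of $z$. Suppose that $\tilde\epsilon=k(z)\epsilon$ and $\tilde\tau=\tau/k(z)+b(z)$. Then $\partial_{\tilde\tau}\tilde\Phi=\partial_\tau\Phi-k'/k$, and therefore $D\tilde\epsilon=-\theta\epsilon^{14}(\partial_{\tilde\tau}\tilde\Phi)\,\tilde\epsilon$. So $D$ has the same form in the new chart, and it is globally defined. The stated properties follow from the formula, as $\Phi$ has degree at most two in $\tau$.
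\end{proof}

Let $R$ be the algebra of functions on $\widehat A$ generated by $g_1,g_2,v_0,v_1,v_2$. By (\ref{eq_c}), it contains $B$. Lemma \ref{lem_D} gives $Dg_i\in\Pc^1_{15}$ and $Dv_k\in\Pc^2_{17}$. The next proposition, which is the key step, shows that $R$ is stable under $D$.

\begin{proposition}\label{prop_algebra}
We have $\Pc^1_{15}\subset g_1R+g_2R$ and $\Pc^2_{17}\subset R$.
\end{proposition}

\begin{proof}
For $i=1,2$, let $I_i:=\bigoplus_j\sigma_i(R\cap\Pc^i_j)$. This is a homogeneous ideal of $B$. Let $\gf\subset B$ be the ideal generated by $g_1$ and $g_2$. The values of $\sigma_1$ at $v_0,v_1,v_2$ are $g_1^2,g_1g_2,g_2^2$. Hence
$$\gf^2\subset I_1\qquad\text{and}\qquad\gf^4\subset I_2.$$

We compute on $\{g_1\neq0\}$, with the fiber coordinate $u:=v_0/g_1^2$. Then $\sigma_i$ is the coefficient of $u^i$. By (\ref{eq_c}),
\begin{equation}\label{eq_v}
v_0=g_1^2u,\qquad v_1=g_1g_2u-{c_1\over g_1},\qquad v_2=g_2^2u-{g_2c_1\over g_1^2}-{c_2\over g_1}.
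\end{equation}
The discriminant $\delta:=v_0v_2-v_1^2\in R$ has only degree one in $u$:
\begin{equation}\label{eq_delta}
\delta=m\,u-{c_1^2\over g_1^2},\qquad\text{where}\quad m:=g_2c_1-g_1c_2.
\end{equation}
Multiplying $\delta$ by $v_0,v_1,v_2$, we get $m\gf^2\subset I_2$.

\smallskip
\noindent{\bf Step 1:} $B_{15}\subset I_2$.

Put $\alpha_1:=c_1^2c_2$ and $\alpha_2:=c_1c_2^2$. By (\ref{eq_basis}), the space $B_{15}$ is spanned modulo $\gf^4$ by the products of $\alpha_1$ and $\alpha_2$ with the cubic monomials in $g$. Since $c_1^3,c_2^3\in\gf^{12}$, we have, modulo $\gf^4$,
$$mc_1^2\equiv-g_1\alpha_1,\qquad mc_2^2\equiv g_2\alpha_2,\qquad mc_1c_2=g_2\alpha_1-g_1\alpha_2.$$
The first two relations show that $I_2$ contains $g_1\alpha_1\gf^2$ and $g_2\alpha_2\gf^2$. It remains to treat $g_2^3\alpha_1$ and $g_1^3\alpha_2$. For these, multiply the third relation by $g_2^2$ and by $g_1^2$ respectively.

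\smallskip
\noindent{\bf Step 2:} $B_{16}\subset I_1$.

By (\ref{eq_basis}), the space $B_{16}$ is spanned modulo $\gf^2$ by $c_1^2c_2^2$. Consider the element $Q:=c_2^2v_0+c_1c_2v_1+c_1^2v_2$ of $R$, of weight $11$. By (\ref{eq_v}),
$$Q=(g_1^2c_2^2+g_1g_2c_1c_2+g_2^2c_1^2)\,u-{g_2c_1^3\over g_1^2}-{2c_1^2c_2\over g_1}.$$
Together with (\ref{eq_delta}), this shows that the coefficient of $u^2$ in $\delta Q$ is
$$g_2^3c_1^3-g_1^3c_2^3=g_2^3p_1-g_1^3p_2=g_1^4\,q_1+g_2^4\,q_2,$$
where $q_1:=g_1^8g_2^3-g_1^{11}$ and $q_2:=g_2^{11}+g_1^3g_2^8$. The coefficient of $u$ in $\delta Q$ is
$$c_1^2c_2^2-2p_1\Big({g_2c_2\over g_1}+{g_2^2c_1\over g_1^2}\Big).$$
So $f:=\delta Q-q_1v_0^2-q_2v_2^2$ belongs to $R\cap\Pc^1_{17}$. Using (\ref{eq_v}) once more, we find
\begin{align*}
\sigma_1(f)&=c_1^2c_2^2-2(p_1-g_2q_2)\Big({g_2c_2\over g_1}+{g_2^2c_1\over g_1^2}\Big)\\
&=c_1^2c_2^2-2(g_1^{10}-g_1g_2^9)(g_1g_2c_2+g_2^2c_1).
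\end{align*}
The last product lies in $\gf^2$. Hence $c_1^2c_2^2\in I_1$.

\smallskip
\noindent{\bf Step 3:} {\it conclusion.}

Let $f\in\Pc^2_{17}$. By Step 1 and (\ref{eq_symbol}), subtracting an element of $R$ brings $f$ into $\Pc^1_{17}$. By Step 2, a second subtraction brings it into $B_{17}\subset R$. So $f\in R$.

Now let $f\in\Pc^1_{15}$. By (\ref{eq_basis}) we have $B_{14}\subset\gf^2$. Therefore
$$f=b_0v_0+b_1v_1+b_2v_2+b,\qquad\text{with}\quad b_k\in B_{12},\ b\in B_{15}.$$
By (\ref{eq_c}), every element of $B$ of positive weight lies in $g_1R+g_2R$. So does $f$.
\end{proof}

\begin{corollary}\label{cor_V}
There are polynomials $a_{ij}$ of weight $14$ and $b_k$ of weight $17$ on $\C^5$ such that the vector field
$$V:=\sum_{i,j=1}^2a_{ij}\,g_j\,{\partial\over\partial g_i}+\sum_{k=0}^2b_k\,{\partial\over\partial v_k}$$
is tangent to $\widehat A$ and coincides there with $D$.
\end{corollary}

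\begin{proof}
By Proposition \ref{prop_algebra}, we can write $Dg_i=\sum_ja_{ij}g_j$ and $Dv_k=b_k$ on $\widehat A$. Then $V$ and $D$ have the same five components at each point of $\widehat A$.
\end{proof}


\section{Proofs of the main results}\label{Proofs}

Fix positive weights $w=(1,1,w_2,\ldots,w_n)$ on $\C^{n+1}$. The quotient
$$Z_w:=\{x\in\C^{n+1}:\ (x_0,x_1)\neq0\}/\C^*$$
is a complex manifold, open in the weighted projective space $\P(w)$. Let $X$ be a connected projective manifold of dimension $n$, and let $H$ be very ample on $X$. An element $s=(s_0,\ldots,s_n)$ of
$$\Sc:=\bigoplus_{i=0}^nH^0(X,H^{w_i})$$
defines a holomorphic map $\varphi_s:X_s\to Z_w$, where $X_s:=X\setminus\{s_0=s_1=0\}$.

Suppose that the $s_i$ have no common zero. Then $\varphi_s$ extends to a morphism $X\to\P(w)$, still denoted by $\varphi_s$, with $\varphi_s^{-1}(Z_w)=X_s$. This morphism is finite because $H$ is ample. Hence it is surjective.

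\begin{lemma}\label{lem_generic}
Let $M\subset Z_w$ be a Levi-flat three-manifold. Then almost every $s\in\Sc$ has the following properties.
\begin{enumerate}
\item[{\rm(a)}] The $s_i$ have no common zero, and $X\setminus X_s$ has codimension at least two.
\item[{\rm(b)}] The map $\varphi_s$ is transverse to the leaves of $M$ at every point of $\varphi_s^{-1}(M)$.
\end{enumerate}
If $\Gc$ is a singular foliation by curves on $Z_w$, then almost every $s$ also satisfies:
\begin{enumerate}
\item[{\rm(c)}] Outside a countable union of complex submanifolds of $X_s$ of codimension at least two, $\varphi_s$ takes regular values of $\Gc$ and is transverse to its leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Sard's theorem in the following form. If a submanifold of $\Sc\times X$ has real codimension $k$, then its slice over almost every $s$ is a submanifold of $X$ of real codimension $k$. In particular, this slice is empty if $k>2n$.

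Each $H^{w_i}$ is very ample. So, for every $x\in X$, the linear map sending $s$ to its $1$-jet at $x$ is onto. This gives (a). It also shows that
$$(s,x)\longmapsto\big(x,\varphi_s(x),d\varphi_s(x)\big)$$
is a holomorphic submersion from $\{(s,x):x\in X_s\}$ to the space $J^1(X,Z_w)$ of $1$-jets of holomorphic maps.

A jet $(x,p,\ell)$ fails to be transverse to a line $T\subset T_pZ_w$ when the induced map $T_xX\to T_pZ_w/T$ is not onto. The linear maps $\C^n\to\C^{n-1}$ which are not onto form a finite union of complex submanifolds of codimension at least two. The singular set of $\Gc$ also has codimension at least two. This proves (c).

Finally, $M$ has real codimension $2n-3$ in $Z_w$. So the jets with $p\in M$ which are not transverse to the leaf of $M$ form a finite union of submanifolds of real codimension at least $(2n-3)+4=2n+1$. This proves (b).
\end{proof}

The next lemma follows the branched covering construction of Levi-flat hypersurfaces, as used for instance in \cite{DD}.

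\begin{lemma}\label{lem_pullback}
Let $M\subset Z_w$ be a minimal Levi-flat three-manifold, and let $s$ satisfy {\rm(a)} and {\rm(b)}. Then some component $\Lambda$ of $\varphi_s^{-1}(M)$ is a minimal Levi-flat three-manifold. Its leaves are mapped by $\varphi_s$ into leaves of $M$.
\end{lemma}

\begin{proof}
Write $\varphi:=\varphi_s$ and $M':=\varphi^{-1}(M)$. This set is compact and nonempty. Let $x\in M'$, and write $M=f^{-1}(\gamma)$ near $\varphi(x)$. By (b), the map $f\circ\varphi$ is a submersion near $x$, and $M'=(f\circ\varphi)^{-1}(\gamma)$ there. So the components of $M'$ are Levi-flat three-manifolds, and $\varphi$ maps leaves into leaves.

By Zorn's lemma, $M'$ contains a nonempty compact union of leaves $\Lambda$ which is minimal for inclusion. All its leaves are dense in it. Since $\varphi$ is finite, it is nonconstant on each leaf, hence open from leaves to leaves. So the intersection of $\varphi(\Lambda)$ with a leaf of $M$ is both open and closed in that leaf. As $M$ is minimal, we get $\varphi(\Lambda)=M$.

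Cover $\Lambda$ by finitely many compact sets $K$. We take each $K$ inside an open set $U$ on which a submersion $f\circ\varphi$ as above has connected fibers. One of the compact sets $\varphi(\Lambda\cap K)$ has interior in $M$. Then $f\circ\varphi(\Lambda\cap K)$ contains an open arc $\gamma'\subset\gamma$, and $\Lambda$ contains $U\cap(f\circ\varphi)^{-1}(\gamma')$.

Thus $\Lambda$ has nonempty interior in $M'$. This interior is a union of leaves, so it is all of $\Lambda$ by minimality. Being open, closed and connected, $\Lambda$ is a component of $M'$.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{thm_main}.}
On $\C^{n+1}$ take the coordinates $(g,v,y)$, where $y=(y_1,\ldots,y_{n-4})$ has weight one. The weights add up to $n+7$. Let $\Ec$ be the weighted Euler field. With the notation of Corollary \ref{cor_V}, put
\begin{equation}\label{eq_Vn}
V_n:=V\quad\text{if }n\leq5,\qquad V_n:=V+\sum_{i,j=1}^2a_{ij}(g,v)\,y_j\,{\partial\over\partial y_i}\quad\text{if }n\geq6.
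\end{equation}
Contract the standard holomorphic volume form of $\C^{n+1}$ with $\Ec$ and $V_n$. We obtain a polynomial $(n-1)$-form $\omega$ of weight $(n+7)+14=n+21$. It vanishes exactly where $\Ec$ and $V_n$ are linearly dependent. Elsewhere its kernel is their span.

View $A$ and $M$ as subsets of $\{y=0\}\subset Z_w$. The field $V_n$ is tangent to $\widehat A\times\{0\}$ and equals $D$ there. By Lemma \ref{lem_D}, the form $\omega$ has no zero over $A$, and its kernel induces on $A$ the Riccati foliation.

We claim that the zero set of $\omega$ has codimension at least two. If not, it contains a hypersurface $\{P=0\}$, where $P$ is weighted homogeneous of weight $j>0$. Over $A$, the polynomial $P$ is a nowhere vanishing section of the pull-back of $L^j$. Measure it with a positively curved metric of $L$. The leaves of $M$ are local sections over $C$, so $-\log|P|$ is strictly subharmonic along them. This is impossible at a point where this function attains its maximum on $M$. The claim follows.

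So $\omega$ defines a singular foliation by curves $\Gc$ on $Z_w$. The set $M$ is saturated by $\Gc$ and lies in its regular locus. Choose $s\in\Sc$ satisfying (a), (b) and (c) of Lemma \ref{lem_generic}.

In a local frame of $H$, the element $s$ is a holomorphic map to $\C^{n+1}$, by which we pull back $\omega$. The form $\omega$ has weight $n+21$ and is annihilated by $\Ec$. Hence these pull-backs glue to a section
$$\omega_s\in H^0(X,\Omega^{n-1}_X\otimes H^{n+21}).$$
For $x\in X_s$, we have $\omega_s(x)\neq0$ if and only if $\varphi_s(x)$ is a regular point of $\Gc$ and $\varphi_s$ is transverse at $x$ to the leaf through it. By (a) and (c), the zero set $E$ of $\omega_s$ has codimension at least two. So $\omega_s$ defines a singular foliation by curves $\Fc$ with $\det N_\Fc\simeq H^{n+21}$.

By (b), the set $\varphi_s^{-1}(M)$ does not meet $E$. Let $\Lambda$ be given by Lemma \ref{lem_pullback}. Its leaves are mapped into leaves of $\Gc$, so they are tangent to the kernel of $\omega_s$. Thus $\Lambda$ is a compact saturated subset of $X\setminus E$ in which every leaf is dense. It has real dimension three, so it is neither a leaf nor $X$.
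\hfill$\square$

\medskip
\noindent{\bf End of the proof of Theorem \ref{thm_family}.}
We keep the same notation and assume $n\geq6$. For $\lambda\in\C$, let $M_\lambda\subset Z_w$ be the graph over $M$ defined by
$$y_1=\lambda g_1,\qquad y_2=\lambda g_2,\qquad y_3=\cdots=y_{n-4}=0.$$
These sets are pairwise disjoint, because $g\neq0$. By (\ref{eq_Vn}) and Corollary \ref{cor_V},
$$V_n(y_i-\lambda g_i)=\sum_{j=1}^2a_{ij}\,(y_j-\lambda g_j),\qquad i=1,2.$$
So $V_n$ is tangent to the corresponding graph over $\widehat A$, and it projects onto $D$. Consequently, $M_\lambda$ is a minimal Levi-flat three-manifold, saturated by $\Gc$ and contained in its regular locus.

The compact set $\varphi_s(E)\subset\P(w)$ is disjoint from $M_0=M$. Hence it is disjoint from $M_\lambda$ when $|\lambda|$ is small enough. For these $\lambda$, property (b) holds for $M_\lambda$ with the same $s$. As before, Lemma \ref{lem_pullback} gives an exceptional minimal set $\Lambda_\lambda\subset\varphi_s^{-1}(M_\lambda)$ of $\Fc$. These sets are pairwise disjoint.
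\hfill$\square$


\section{Applications: harmonic currents and threefolds}\label{Applications}

On a compact K\"ahler surface, a foliation with hyperbolic singularities and no directed positive closed current has a unique directed harmonic current of mass one. This is due to Forn\ae ss and Sibony \cite{FS} for $\P^2$, and to Dinh, Nguy\^en and Sibony \cite{DNS} in general. In higher dimension, the regular locus alone can carry a very large family of harmonic currents.

\begin{theorem}\label{thm_currents}
Let $X$ be a connected projective manifold of dimension at least $6$. Then some singular foliation by curves on $X$ has uncountably many extremal directed harmonic currents with pairwise disjoint supports. These supports avoid the singular set, and none of these currents is closed.
\end{theorem}

\begin{proof}
Take the foliation $\Fc$ of Theorem \ref{thm_family}. Normalize masses with a positive curvature form $\Omega$ of the ample bundle $\det N_\Fc$. The directed harmonic currents of mass one supported by $\Lambda_\lambda$ form a compact convex set, which is nonempty by Theorem \ref{thm_Garnett}. It is a face of the convex set of all directed harmonic currents of mass one. The Krein--Milman theorem therefore gives an extremal current $T_\lambda$ supported by $\Lambda_\lambda$.

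On $X\setminus E$, holonomy defines a flat connection on $\det N_\Fc$ along the leaves. Extend it to a smooth connection on $X\setminus E$, using a partition of unity. The resulting Chern form $\Omega'$ vanishes on the leaves, and $\Omega-\Omega'$ is exact on $X\setminus E$. If $T_\lambda$ were closed, we would get $1=\langle T_\lambda,\Omega\rangle=\langle T_\lambda,\Omega'\rangle=0$.
\end{proof}

If we only ask for the Levi-flat manifold, Proposition \ref{prop_algebra} is no longer needed and one dimension can be saved.

\begin{theorem}\label{thm_threefold}
Every connected projective manifold of dimension at least $3$ contains a compact real analytic Levi-flat three-manifold all of whose leaves are dense in it.
\end{theorem}

\begin{proof}
By Theorem \ref{thm_main}, we may assume that the dimension is three. Let $C'$ be the smooth curve $c^2=g_1^6+g_2^6$ in $\P(1,1,3)$. Let $L'$ be its bundle of functions of weight one, which has degree two.

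On $\C^4$ take coordinates $(g_1,g_2,v_0,v_1)$ of weights $w=(1,1,2,2)$, and put $c=g_2v_0-g_1v_1$. The equation of $C'$ now defines a smooth surface $A'\subset Z_w$. The translations $v\mapsto v+s(g_1,g_2)$ make it an affine bundle over $L'$.

As in Lemma \ref{lem_curve}, the sections of $L'^2$ are the quadratic forms in $g$. Since $c$ is not a polynomial in $g$, the bundle $A'$ has no holomorphic section. Proposition \ref{prop_circle} gives a minimal Levi-flat three-manifold in $A'$, and so in $Z_w$. We conclude by Lemmas \ref{lem_generic} and \ref{lem_pullback}.
\end{proof}

\begin{remark}\rm
We end with the limits of these results and the questions that they raise.

\noindent 1) The minimal set problem on $\P^2$ and $\P^3$ is not settled here. In Theorem \ref{thm_threefold}, the leaves belong to a foliation of a surface, and we do not extend it to the ambient threefold. Does every projective threefold carry a foliation by curves with an exceptional minimal set?

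\noindent 2) Our foliations are not generic. We have no control on their singular sets beyond the codimension, and we do not claim that the minimal sets persist under perturbation. In particular, Theorem \ref{thm_currents} says nothing about foliations with only hyperbolic singularities. Does every projective manifold of large dimension carry an open set of foliations with exceptional minimal sets?

\noindent 3) Corr\^ea and Fern\'andez-P\'erez \cite{CFP} conjecture that Theorem \ref{thm_AB} extends to foliations of codimension $r$ with ample normal determinant when $n\geq2r+1$. Our examples have $r=n-1$, so they lie outside this range. They show that a condition on the codimension is needed on every projective manifold of dimension at least four.
\end{remark}

\end{document}
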